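\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{tikz}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\Mt}{{\widetilde M}}
\newcommand{\df}[1]{\emph{#1}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\Sing}{Sing}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Pseudo-Anosov flows, slitherings and finite covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A flow on a closed three-manifold is \df{virtually foliated} when its lift to
some finite cover is transverse to a foliation. Thurston proved that a
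slithering of a hyperbolic three-manifold around $S^1$ is regulated by a
pseudo-Anosov flow. In the converse direction, he conjectured that every
pseudo-Anosov flow is virtually foliated.

\textbf{I.}
The conjecture is false, even for flows without perfect fits on closed
hyperbolic three-manifolds. In particular, such a flow need not come from a
slithering in any finite cover.

\textbf{II.}
The obstruction is one of parity. Counterexamples arise by covering and Dehn
surgery from every pseudo-Anosov mapping torus with an odd-pronged singularity.
A pseudo-Anosov flow with no odd-pronged orbit has a transverse foliation in a
cover of degree at most two.

\textbf{III.}
Let $M$ be closed, oriented and hyperbolic. A homomorphism
$\pi_1(M)\to\widetilde{\Homeo_+}(S^1)$ is the holonomy of a slithering if and
only if its rotation number is unbounded and has coarsely connected level sets.
This analogue of Stallings' fibration theorem rests on a theorem of Calegari
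and Loukidou. Statements I and II do not.
\end{abstract}
\maketitle
\tableofcontents

\section{Flows and transverse foliations}

\begin{definition}
A codimension one $C^0$ foliation $\F$ of a closed oriented three-manifold $M$
is \df{transverse} to a flow $\phi$ if $M$ is covered by charts
$D^2\times(-1,1)$ in which the plaques are the horizontal disks and the flow
lines are vertical. The flow is \df{virtually foliated} if its lift to some
finite cover has a transverse foliation.

Let $\widetilde{\Homeo_+}(S^1)$ be the group of homeomorphisms of $\R$ that
commute with $x\mapsto x+1$. A \df{slithering} with \df{holonomy}
$\rho:\pi_1(M)\to\widetilde{\Homeo_+}(S^1)$ is a $\rho$-equivariant fibration
$s:\Mt\to\R$ of the universal cover. A flow \df{regulates} it if $s$ maps each
flow line of $\Mt$ homeomorphically onto $\R$.
\end{definition}

These notions depend only on the orbit equivalence class of the flow, so we
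work with topological pseudo-Anosov flows. The transitive ones have smooth
models \cite{AT}. Singular orbits have at least three prongs.

\begin{example}
A suspension flow is transverse to the fibers, and regulates a slithering whose
holonomy acts by translations. A smooth Anosov flow need not have a transverse
foliation. However, its stable foliation is co-orientable in a double cover,
and there it can be tipped slightly so as to cross the flow. Thus Anosov flows
are virtually foliated.
\end{example}

Thurston \cite{Th} characterized the three-manifolds that slither around $S^1$
by their uniform foliations. For hyperbolic $M$ he constructed a regulating
pseudo-Anosov flow, and used it to produce a sphere-filling curve. Calegari
\cite{Cal} and Fenley \cite{Fe1} extended the construction of the flow to
$\R$-covered foliations. The resulting flows have no perfect fits (the
definition is recalled in section \ref{s:fits}), and Fenley \cite{Fe2} showed
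that this property alone yields the sphere-filling curve. Flows without perfect
fits are therefore the natural candidates for a converse to Thurston's theorem.

A converse needs finite covers, since there are flows with no transverse
foliation. Some live on manifolds with no taut foliation at all; see the
discussion in \cite{BWZ}. Zung \cite{Zu} found an obstruction of Milnor--Wood
type for surgeries on a flow whose single singular orbit has cyclically
permuted prongs, and Massoni and Zung \cite{MZ} describe the shape of the set of
surgery slopes that allow a transverse foliation. Neither of these two sources
of examples is stable under covers: closed hyperbolic three-manifolds virtually
fiber \cite{Ag}, and a permutation of prongs can be unwrapped. Thurston
\cite[\S8]{Th} conjectured that every pseudo-Anosov flow is virtually foliated.

Our main result, theorem \ref{t:main}, disproves this. We arrange finitely many
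\emph{corners} in patterns around odd-pronged singularities, and link the
corners in pairs by Dehn surgery. A transverse foliation has to \emph{tilt} at
least one corner of every pair. On the other hand, it cannot tilt too many
corners of any one pattern, and the totals disagree. Both constraints are local
in $\Mt$, so passing to a cover multiplies both totals by the degree.

The closest earlier work is \cite{Zu}, where transverse foliations are compared
with the partial order on rectangles in order to carry them by a veering
triangulation. We borrow the idea of that comparison, though not the theorem.
The final count is a form of mass transport, in the spirit of the obstructions
to extending invariant random orders in \cite{GLM}.

\section{Monotone sections}

We begin with the positive results. Let $E\to M$ be a bundle of oriented lines,
with a foliation transverse to the fibers that is defined on all of $E$ or near
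a zero section. For a section $u$, let $P_tu(x)$ be the result of transporting
$u(\phi_tx)$ back to $x$ along the flow line. The next lemma is a nonlinear
substitute for the averaging used to construct cross-sections to flows, as in
\cite{Fr1}.

\begin{lemma}\label{l:monotone}
Suppose that $P_Tu<u$ for some $T>0$, and that $P_tu'$ is defined whenever
$0\le t\le T$ and $P_Tu\le u'\le u$. Then there is a section $w$ that strictly
decreases along flow lines, in the local trivializations given by the foliation
of $E$. Its local level sets form a foliation transverse to $\phi$.
\end{lemma}
\begin{proof}
The region between $P_Tu$ and $u$ is a trivial interval bundle. Fill it by a
strictly increasing continuous family of sections $u_\theta$, with $u_0=P_Tu$
and $u_T=u$, and put
\[
w=\min_{0\le\theta\le T}P_\theta u_\theta .
\]
The terms for $\theta=0$ and $\theta=T$ agree, so at any $x$ the minimum is
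attained at some $\theta>0$. For small $h>0$,
\[
P_hw(x)\le P_\theta u_{\theta-h}(x)<P_\theta u_\theta(x)=w(x).
\]
Since $w$ is continuous, it strictly decreases along flow lines. In a flow box
we may therefore replace the time coordinate by $w$, which gives the required
charts.
\end{proof}

The rotation number $\rot_\rho(g)=\lim\rho(g)^n(0)/n$ is a quasimorphism on
$\pi_1(M)$. We regard quasimorphisms as functions on $\Mt$, defined up to
bounded error. Following \cite{CL1,CL2}, a quasimorphism is \df{uniform} if it
is unbounded and its coarse level sets are coarsely connected. It is
\df{adapted} to a flow if it restricts to a quasi-isometry from each flow line
of $\Mt$ to $\R$.

\begin{proposition}\label{p:adapted}
A transitive pseudo-Anosov flow $\phi$ regulates a slithering with holonomy
$\rho$ if and only if $\rot_\rho$ is adapted to $\phi$.
\end{proposition}
\begin{proof}
Let $u:\Mt\to\R$ be any continuous $\rho$-equivariant map, that is, a section
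of the associated line bundle. It is within a bounded distance of $\rot_\rho$.
The increment $\Delta(x,t)=u(\phi_tx)-u(x)$ changes by less than $1$ when a deck
transformation is applied to $x$.

Suppose that $\Delta(x,t)\to+\infty$ as $t\to\infty$ for every $x$. By
compactness there is a $T_0$ such that every $x$ has a time $t\in(0,T_0]$ with
$\Delta(x,t)>1$. Increments add along flow lines, so $\Delta(x,t)$ grows
linearly, uniformly in $x$. Applied to a slithering regulated by $\phi$ (with
the flow reversed if necessary), this shows that $\rot_\rho$ is adapted.

Conversely, if $\rot_\rho$ is adapted, then $u$ is coarsely increasing or
coarsely decreasing on each flow line. The type is invariant under deck
transformations, and is shared by flow lines that are asymptotic in either
direction. By transitivity every stable leaf in $M$ meets every unstable leaf,
so there is only one type. After reversing the flow if necessary, we get
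$u\circ\phi_T<u$ for some $T>0$. Lemma \ref{l:monotone} gives an equivariant map
$s$ that is strictly monotone on flow lines. Since $s-u$ is bounded, $s$ maps
each flow line onto $\R$. The flow lines then identify $\Mt$ with
$s^{-1}(0)\times\R$, so $s$ is a fibration.
\end{proof}

Calegari and Loukidou, using work of Kim and of Calegari--Zung, prove the
following \cite[$G$-Equivalence Theorem and the discussion after it]{CL2}.
\emph{For $M$ closed, oriented and hyperbolic, a quasimorphism on $\pi_1(M)$ is
uniform if and only if it is adapted to a pseudo-Anosov flow without perfect
fits. The quasimorphisms adapted to one such flow form a connected component of
the space of uniform quasimorphisms.} With this, the uniform foliation in
Thurston's characterization can be replaced by a condition on the group alone.
(See \cite{HT} for a coarse geometric result in the same direction.)

\begin{theorem}\label{t:stallings}
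Let $M$ be a closed oriented hyperbolic three-manifold. A homomorphism
$\rho:\pi_1(M)\to\widetilde{\Homeo_+}(S^1)$ is the holonomy of a slithering if
and only if $\rot_\rho$ is uniform.
\end{theorem}
\begin{proof}
The fibers of a slithering $s$ are connected, and the Hausdorff distance
between two of them is bounded in terms of the difference of their values
\cite[\S2]{Th}. Since $s-\rot_\rho$ is bounded, $\rot_\rho$ is uniform.
Conversely, a uniform $\rot_\rho$ is adapted to a pseudo-Anosov flow. The flow
is transitive because $M$ is atoroidal \cite{Mo}, and proposition
\ref{p:adapted} applies.
\end{proof}

The same lemma handles even numbers of prongs. It is well known that a
co-orientable stable foliation can be converted into a taut foliation (see for
instance \cite{BWZ}), and we include this case only for contrast.

\begin{proposition}\label{p:even}
If every singular orbit of a pseudo-Anosov flow has an even number of prongs,
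then the flow has a transverse foliation in a cover of degree at most two.
\end{proposition}
\begin{proof}
The co-orientation cover of the stable foliation is unbranched, so we may
assume the foliation is co-oriented. Near a regular point, take a function that
is constant on stable plaques and increases across them. Near a $2k$-pronged
orbit a cross-section is a $k$-fold branched cover of the $(x,y)$-plane, and we
take the function $x$, which the return map multiplies by a positive constant.
These functions differ by germs of increasing homeomorphisms of $\R$. They
therefore define a Haefliger structure, and so a line bundle $E$ foliated near
its zero section.

A point slightly above zero in $E_x$ records the far end of a short unstable
arc that leaves $x$ in the positive direction. (An arc that runs into a
singular orbit is continued along an outgoing prong.) Transporting the point
backward amounts to flowing the arc backward, and short unstable arcs stay
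short and shrink uniformly. Thus for all sufficiently small positive sections
$u$, the section $P_tu$ is defined for all $t\ge0$ and tends uniformly to zero.
Now apply lemma \ref{l:monotone}.
\end{proof}

\section{Leaves and sheets}\label{s:sheets}

In this section $\F$ is transverse to a pseudo-Anosov flow $\phi$ whose closed
orbits are dense. No closed orbit can cross the boundary of a Reeb component,
so there are no Reeb components. By Novikov's theorem (\cite{No}; see \cite{So}
for $C^0$ foliations), the lifted foliation of $\Mt$ has no closed
transversals. Hence each of its leaves $\ell$ is closed and separates $\Mt$ into
two open sides. Flow lines cross from $\ell^-$ to $\ell^+$, and never cross
back.

\begin{lemma}\label{l:sides}
Let $\ell$ and $m$ be leaves in $\Mt$, and let $\gamma$ be a lift of a closed
orbit.
\begin{enumerate}
\item[a.] If $\ell^+$ meets $m^+$ and $\ell^-$ meets $m^-$, then one of $\ell^+$
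and $m^+$ contains the other. In particular, if a flow line crosses $\ell$
strictly before $m$, then $m^+\subsetneq\ell^+$.
\item[b.] If the stable leaf of $\gamma$ meets $\ell^+$, then so does $\gamma$.
If the unstable leaf of $\gamma$ is not contained in $\ell^+$, then $\gamma$
meets $\ell^-$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\ell\ne m$, the side of $\ell$ facing away from $m$ is disjoint from the
side of $m$ facing away from $\ell$. This gives (a).

By compactness there is a $\delta>0$ such that any leaf meeting the
$\delta$-ball about a point $x$ meets the segment $\phi_{(-1,1)}(x)$. So if
$y\in\ell^+$, the $\delta$-ball about $\phi_t(y)$ lies in $\ell^+$ for all
$t\ge1$. When $y$ is on the stable leaf of $\gamma$, these balls eventually meet
$\gamma$. Likewise, if $y\notin\ell^+$, the $\delta$-ball about $\phi_{-t}(y)$
lies in $\ell^-$ for all $t\ge1$. This gives (b).
\end{proof}

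A leaf can oscillate wildly in the flow direction, by an amount that depends on
$\F$, and therefore on the cover. We need a measure of its height that ignores
the oscillation.

\begin{definition}
A \df{sheet} is a continuous map of a square into $\Mt$. A \df{crossing} is a
path in the square from its left side to its right side. The sheet is
\df{above} a leaf $\ell$ if some crossing is mapped into $\ell^+$.
\end{definition}

\begin{lemma}\label{l:critical}
Let $R_0$ and $R_1$ be sheets such that, for every $q$ in the square, $R_1(q)$
is strictly later than $R_0(q)$ on the same flow line. Then there is a leaf
$\ell$ such that $R_1$ is above $\ell$ and $R_0$ is not.
\end{lemma}
\begin{proof}
Suppose not. Then every leaf is \emph{high} ($R_1$ is not above it) or
\emph{low} ($R_0$ is above it). Each point of the square has a neighborhood $V$
and a leaf $\ell_V$ with $R_0(V)\subset\ell_V^-$ and $R_1(V)\subset\ell_V^+$.
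Cover the square by finitely many such $V$. By the Hex theorem \cite{Ga},
either the sets with high leaves cover a crossing, or the sets with low leaves
cover a path from top to bottom. Call the path $\alpha$, and consider only those
$V$ of the relevant kind that meet $\alpha$.

In the first case choose $V$ with $\ell_V^+$ maximal under inclusion. If
$R_1(q)\in\ell_V$ for some $q\in\alpha\cap V'$, then a flow line crosses
$\ell_{V'}$ strictly before $\ell_V$, contrary to maximality. So the connected
set $R_1(\alpha)$ misses $\ell_V$, and it meets $\ell_V^+$. It is therefore
contained in $\ell_V^+$, and $\ell_V$ is not high.

In the second case choose $V$ with $\ell_V^+$ minimal. The same argument gives
$R_0(\alpha)\subset\ell_V^-$. Every crossing meets $\alpha$, so $\ell_V$ is not
low.
\end{proof}

\section{Odd polygons}

Let $f$ be an orientation-preserving pseudo-Anosov homeomorphism of a closed
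oriented surface, with a singularity having an odd number $p\ge3$ of prongs. We
use the flat structure in which $f$ stretches the horizontal direction by
$\lambda>1$ and shrinks the vertical direction by $\lambda$. A \df{rectangle} is
an isometrically immersed Euclidean rectangle with horizontal and vertical
sides. A quadrant at a regular point is \df{positive} if it is the first or
third quadrant in an oriented flat chart. A \df{corner} is a regular point
together with a positive quadrant. It is bounded by a horizontal ray and a
vertical ray.

The cone of angle $p\pi$ is divided by its horizontal and vertical prongs into
$2p$ sectors, which we number counterclockwise. For $i\in\Z/p$, identify sectors
$2i$, $2i+1$ and $2i+2$ with the first three quadrants of the plane, and mark
\[
A_i=(2,2),\qquad B_i=(-3,1),\qquad C_i=(-1,3).
\]
In this chart $A_{i+1}=(-2,-2)$. Make the points into corners by giving $A_i$
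and $C_i$ the quadrant that opens down and to the left, and giving $B_i$ the
quadrant that opens up and to the right (figure \ref{f:polygon}).

\begin{figure}[htbp]
\centering
\begin{tikzpicture}[scale=.75]
\fill[gray!20] (-2,0) rectangle (2,2);
\fill[gray!20] (-2,-2) rectangle (0,0);
\fill[gray!20] (-3,1) rectangle (-1,3);
\draw[dashed] (-3.8,0)--(3,0);
\draw[dashed] (0,-2.7)--(0,3.5);
\draw (-3,1) rectangle (2,2);
\draw (-3,1) rectangle (-1,3);
\draw (-2,-2) rectangle (-1,3);
\fill (2,2) circle (2.5pt) node[above right] {$A_i$};
\fill (-3,1) circle (2.5pt) node[below left] {$B_i$};
\fill (-1,3) circle (2.5pt) node[above] {$C_i$};
\fill (-2,-2) circle (2.5pt) node[below left] {$A_{i+1}$};
\fill (0,0) circle (2pt);
\end{tikzpicture}
\caption{Three consecutive sectors of a polygon. It takes three edges to turn
through an angle $\pi$, so going around an odd-pronged singularity takes an odd
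number of edges.}\label{f:polygon}
\end{figure}

We use two kinds of \df{pattern}. Each is a disk with corners on its boundary.
An \df{arrow} $c\to c'$ records that the horizontal ray of $c$ meets the
vertical ray of $c'$ without leaving the disk.

A \df{ring} has the $p$ corners $A_i$, with arrows $A_i\to A_{i+1}$. Its disk is
the right-angled $2p$-gon cut out by their rays.

A \df{polygon} has all $3p$ corners. Its disk is the same $2p$-gon, together
with the $p$ rectangles spanned by $B_i$ and $C_i$. Its \df{edges} are the
rectangles spanned by consecutive points of the cycle
\[
A_0,\;B_0,\;C_0,\;A_1,\;B_1,\;C_1,\;\dots,\;C_{p-1}.
\]
An edge occupies the chosen quadrant at both ends, so it gives an arrow in each
direction.

The edges are the only rectangles that miss the cone point and have a diagonal
of positive slope joining two marked points. Indeed, the two points must lie in
the same or adjacent sectors, and the remaining such pairs, $A_iC_i$ and
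$B_iA_{i+1}$, have negative slope. All of this persists if each coordinate is
perturbed by less than $1/5$, and we allow such perturbations.

Write $3p=2m+1$. A set of corners that contains no directed cycle of arrows has
at most $m$ elements in a polygon, and at most $p-1$ in a ring. Call these
numbers the \df{capacities} of the patterns.

\begin{lemma}\label{l:network}
There is a finite family of patterns, arranged in layers, and a partition of
all their corners into pairs, called \df{links}, such that
\begin{enumerate}
\item[a.] every link joins consecutive layers, and no edge of a polygon joins
two corners that are both linked to the layer below;
\item[b.] the number of links exceeds the total capacity.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $r$ with $(1+1/m)^r>m/3$, and put $o_j=3p\,m^{r-j}(m+1)^j$. There will be
$o_j$ links from layer $j$ to layer $j+1$. Layer $0$ consists of $o_0/3p$
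polygons, with all corners linked upward. For $1\le j\le r$, layer $j$ consists
of $o_{j-1}/m$ polygons, each with $m$ pairwise non-adjacent corners linked
downward and the other $m+1$ linked upward. Layer $r+1$ consists of $o_r/p$
rings. The total capacity is
\[
\frac{m\,o_0}{3p}+(o_0+\dots+o_{r-1})+\frac{p-1}{p}\,o_r ,
\]
which is less than $o_0+\dots+o_r$ because $o_r>m\,o_0/3$.
\end{proof}

For $p=3$ and $r=2$ there are $549$ links, and the capacity is $538$. The rings
and the layers serve only to avoid perfect fits. For the obstruction alone, two
polygons linked to each other would do.

We now realize the family in a surface. Given finite sets $P$ and $\Sigma$, call
a rectangle \df{empty} if its interior misses $P$, $\Sigma$ and the singular set
$\Sing$.

\begin{proposition}\label{p:realize}
Some power of $f$ lifts to a map $F$ of a finite cover $X$ with the following
properties. There are disjoint finite $F$-invariant sets $P$ and $\Sigma$ of
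regular points. The set $P$ has one point for each link, and $F$ fixes each
point of $P$ together with its four quadrants. Moreover:
\begin{enumerate}
\item[i.] Every pattern has a copy in $X$, up to rescaling the horizontal and
vertical directions, that meets $P\cup\Sigma$ only at its corners. The two
corners of a link are the two positive quadrants at its point of $P$.
\item[ii.] Every empty rectangle with a diagonal of positive slope joining
points of $P$ is the image of an edge under a power of $F$.
\item[iii.] Every quadrant at every $v\in P$ contains an empty rectangle with a
diagonal from $v$ to a point of $\Sigma\cup\Sing$.
\item[iv.] The areas of empty rectangles are bounded.
\end{enumerate}
\end{proposition}
\begin{proof}
Pass to a finite cover $X$ and to a power of $f$, still called $f$, so that each
pattern has its own $p$-pronged singularity, fixed by $f$ with all its prongs.
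Scale the metric so that the disks of radius $100$ about these points are
disjoint standard cones, and draw each pattern in its cone. In each sector we
use the absolute values of the coordinates, so that
$f(x,y)=(\lambda x,y/\lambda)$. Our periodic points will form the even layers at
time $0$, and the odd layers half a period later.

\smallskip
\emph{The transitions.}
The corners of $X$ form the orientation double cover of $X\setminus\Sing$. This
cover is connected because $p$ is odd, and $f$ induces a pseudo-Anosov map of
its completion. Hence every sufficiently long horizontal segment in the cover
crosses any given vertical segment.

Consider a link, with a corner $c$ in an even layer and a corner $c'$ in an odd
layer. Lift the sector of $c$ to the double cover using the quadrant of $c$.
Lift the sector of $c'$ using the quadrant \emph{opposite} to that of $c'$. Let
$J$ and $I$ be the segments of radius $1/10$ about the projections of $c$ to the
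horizontal and vertical prongs of its sector, and define $J'$ and $I'$
similarly. Fix $k$ so large that, for every link, $f^k(J)$ meets $I'$ and
$f^k(J')$ meets $I$ in the double cover. Choose points
\[
h=(x_0,0)\in J,\quad f^k(h)=(0,y_0')\in I',\qquad
h'=(x_0',0)\in J',\quad f^k(h')=(0,y_0)\in I.
\]
The corners that project to any one horizontal prong do so at different
distances, taken from $1,2,3$. So the points $h$ of different links are
distinct, and so are the points $h'$.

Choose $\epsilon\in(0,1)$ such that, for each $j\in\{0,\dots,k\}$, the points
$f^j(h)$ of different links are more than $\epsilon$ apart, and likewise the
points $f^j(h')$. We also require that no straight segment of length at most
$\epsilon$ return to its starting point. Periodic points are dense, so there is
a finite $f$-invariant set $\Sigma$ of regular points with this property:
\begin{itemize}
\item[($*$)] a rectangle with aspect ratio in $[1/\lambda,\lambda]$ whose
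interior misses $\Sigma\cup\Sing$ has diagonal shorter than $\epsilon$.
\end{itemize}
Any rectangle can be given such an aspect ratio by a power of $f$, so (iv)
follows.

\smallskip
\emph{The periodic points.}
For large $n$, we look for a point $v=\lambda^{-n}(\alpha,\beta)$ in the sector
of $c$ and a point $v'=\lambda^{-n}(\alpha',\beta')$ in the sector of $c'$ that
are interchanged by $f^{2n+k}$. Near $h$, the map $f^k$ has the form
$(x,y)\mapsto(\pm\lambda^k(x-x_0),\,y_0'\pm\lambda^{-k}y)$, and similarly near
$h'$. With $\tau=\lambda^{-2n-k}$, the conditions are
\[
\alpha=x_0\pm\tau\alpha',\quad \beta'=y_0'\pm\tau\beta,\quad
\alpha'=x_0'\pm\tau\alpha,\quad \beta=y_0\pm\tau\beta'.
\]
There is a unique solution, and $(\alpha,\beta,\alpha',\beta')$ tends to
$(x_0,y_0,x_0',y_0')$ as $n\to\infty$. Put $N=4n+2k$ and $F=f^N$, and let $P$ be
the set of the points $v$. The orbit closes up in the double cover, so $F$ fixes
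the quadrants at $v$.

For large $n$, the set $P$ forms tiny copies of the patterns in the even layers,
and $f^{N/2}(P)$ forms tiny copies of those in the odd layers. All these copies
miss $\Sigma$. Pull the odd ones back by $f^{N/2}$. Our choice of lifts makes the
two corners of each link opposite, and (i) follows.

\smallskip
\emph{Close encounters.}
Take $n$ large, and let $i$ be any integer. If $i$ is at least $n$ away from
every multiple of $N/2$, then the points of $f^i(P)$ are close to the points
$f^j(h)$, or to the points $f^j(h')$, for a single $j$. They are then more than
$\epsilon$ apart. At all other times they lie in the cones of their patterns,
with coordinates less than $4$, and move linearly.

Given a rectangle as in (ii), choose $i$ so that ($*$) applies to its image
under $f^i$. The ends of the diagonal are distinct and less than $\epsilon$
apart. So $i$ is a time of the second kind, and the image lies in a single cone.
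It misses the cone point, since each of its sides contains a point that is on no
prong of the cone. Move it linearly to the nearest multiple of $N/2$. It becomes
a rectangle of positive slope between two marked points of one pattern, and so
it is an edge. This proves (ii).

For (iii), grow a square in the given quadrant at $f^n(v)$ until it first runs
into $f^n(P)\cup\Sigma\cup\Sing$. By ($*$) the point it hits is within $\epsilon$
of $f^n(v)$, so that point belongs to $\Sigma\cup\Sing$. It is not on a ray of
$f^n(v)$, since a leaf contains at most one periodic point. It therefore spans
an empty rectangle with $f^n(v)$, which we pull back by $f^n$.
\end{proof}

\section{Surgery and counting}\label{s:count}

Form the mapping torus $X\times\R/\bigl((q,t+1)\sim(F(q),t)\bigr)$, with the flow
that increases $t$. Blow up the orbits through $P\cup\Sigma$ to tori, obtaining a
compact manifold $Y$ with a flow. We recall Fried's surgery \cite{Fr2}. On each
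boundary torus choose a slope that meets the curves of the stable prongs at
least twice. Foliate the torus by circles of this slope transverse to the flow,
and collapse the circles. The result is a closed manifold $M$ with a
pseudo-Anosov flow $\phi$, and a map $Y\to M$ that is a homeomorphism on the
interior and moves strictly forward along flow lines. The number of prongs of a
new core orbit is the intersection number just mentioned. Closed orbits remain
dense, in $M$ and in its finite covers.

On the torus of a point $v\in P$, let $\mu_0$ be the counterclockwise circle of
directions at $v$, and let $\mu_1$ be the closed orbit along a prong. We use the
slope
\[
\mu=\mu_0+2b\,\mu_1 ,
\]
where $b$ is a large positive integer. The new core is a regular orbit, whose
four quadrants correspond to those of $v$. On the tori from $\Sigma$ we use any
slopes that give at least three prongs. Let $\Lambda$ be the stretch factor of
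$F$.

For each corner $c$ of a pattern, take flat coordinates in which its point is
the origin and its quadrant is the first. Define two thin rectangles
\[
U(c)=[0,L]\times[-\eta,\eta],\qquad S(c)=[-\eta,\eta]\times[0,L].
\]
Choose $L$ so that $L-1$ exceeds the lengths of all the ray segments involved in
arrows. Then choose $\eta<1$ smaller than all those lengths, and so small that
the rectangles meet $P\cup\Sigma\cup\Sing$ only at the origin. Neither $L$ nor
$\eta$ depends on $b$. We assume from now on that
\begin{equation}\label{e:b}
\Lambda^b\ge L/\eta .
\end{equation}

Place the patterns and rectangles in the fiber $t=0$. In $Y$, the origin of each
rectangle blows up to a half circle, which we count as part of the side that
contained it. Let $\widetilde Y$ be the cover of $Y$ pulled back from $\Mt$. The
disk of a pattern is simply connected, so its lifts to $\widetilde Y$ are
permuted simply transitively by $\pi_1(M)$. A lifted corner $c$ belongs to just
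one lifted pattern. It determines a lift $\gamma_c$ of a core orbit, and lifts
of its two rectangles. We regard these as sheets in $\Mt$, again called $U(c)$
and $S(c)$. The left side of $U(c)$ lies in the stable leaf of $\gamma_c$, and
the bottom of $S(c)$ lies in its unstable leaf. Let $U_-(c)$ be the sheet
obtained by flowing $U(c)$ backward for time $1/2$ in $\widetilde Y$.

The \df{partner} $c^*$ of a lifted corner $c$ is obtained by going halfway along
$\mu$: make a counterclockwise half turn about the boundary component, and flow
for time $b$. It is a lift of the other corner of the link. Since $\mu$ is
null-homotopic in $M$, we have $c^{**}=c$. The pairing commutes with $\pi_1(M)$.

Now suppose that $\F$ is a foliation of a finite cover $M'$ of $M$, transverse
to the lifted flow. Section \ref{s:sheets} applies to its leaves in $\Mt$.

\begin{lemma}\label{l:pass}
Let $\ell$ be a leaf.
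\begin{enumerate}
\item[a.] If $c\to c'$ is an arrow of a lifted pattern and $U(c)$ is above
$\ell$, then $S(c')$ is above $\ell$.
\item[b.] If $S(c)$ is above $\ell$, then $U_-(c^*)$ and $U(c^*)$ are above
$\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), the two rectangles cross like a plus sign, in a square of side $2\eta$.
So every crossing of $U(c)$ contains a crossing of $S(c')$.

For (b), continue the coordinates of $c$ through the second quadrant into the
third. In these coordinates $U(c^*)$ is the rectangle
\[
[-\Lambda^{-b}L,\,0]\times[-\Lambda^b\eta,\,\Lambda^b\eta]
\]
at time $b$. Take a crossing of $S(c)$ in $\ell^+$, and push it off the half
circle, which is possible because $\ell^+$ is open. By \eqref{e:b} it has a
subpath that joins the two vertical sides of $[-\Lambda^{-b}L,0]\times[0,L]$,
and this is a strip running across the rectangle above. Flow the subpath for
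time $b-1/2$, or for time $b$. It stays in $\ell^+$ and becomes the required
crossing.
\end{proof}

\begin{definition}
A lifted corner $c$ is \df{tilted} if there is a leaf $\ell$, called a
\df{witness}, such that $U(c)$ is above $\ell$ and $S(c)$ is not.
\end{definition}

Roughly, a witness climbs as it passes from the horizontal ray of $c$ to the
vertical ray. The surgery forces leaves to climb a long way as they go around
the core, and the next lemma locates the climb.

\begin{lemma}\label{l:pair}
At least one of $c$ and $c^*$ is tilted.
\end{lemma}
\begin{proof}
By lemma \ref{l:critical} there is a leaf $\ell$ such that $U(c)$ is above $\ell$
and $U_-(c)$ is not. If $S(c)$ is not above $\ell$, then $c$ is tilted.
Otherwise $U(c^*)$ is above $\ell$, by lemma \ref{l:pass}(b). But $S(c^*)$ is not
above $\ell$, or the same lemma would put $U_-(c^{**})=U_-(c)$ above $\ell$. So
$c^*$ is tilted.
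\end{proof}

\begin{lemma}\label{l:cycle}
The tilted corners of a lifted pattern contain no directed cycle of arrows.
\end{lemma}
\begin{proof}
First observe that if $\ell$ is a witness for $c$, then $\gamma_c$ meets both
sides of $\ell$. Indeed, a crossing of $U(c)$ in $\ell^+$ starts on the stable
leaf of $\gamma_c$. The bottom of $S(c)$ is a crossing, so it is not contained
in $\ell^+$, and it lies in the unstable leaf of $\gamma_c$. Now apply lemma
\ref{l:sides}(b).

Let $c\to c'$ be an arrow between tilted corners, with witnesses $\ell$ and $m$.
We claim that $m^+\subsetneq\ell^+$, which rules out cycles. By lemma
\ref{l:pass}(a), $S(c')$ is above $\ell$. It is not above $m$, so
$\ell^+\not\subset m^+$.

A crossing of $S(c')$ in $\ell^+$ meets the stable leaf of $\gamma_{c'}$, so
$\gamma_{c'}$ meets $\ell^+$. It also meets $m^+$, and its far future lies in
$\ell^+\cap m^+$. Next, the horizontal ray of $c$ contains a crossing of $S(c')$,
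which cannot lie in $m^+$. So the unstable leaf of $\gamma_c$ is not contained
in $m^+$, and $\gamma_c$ meets $m^-$. It also meets $\ell^-$, and its far past
lies in $\ell^-\cap m^-$. The claim now follows from lemma \ref{l:sides}(a).
\end{proof}

\begin{proposition}\label{p:obstruction}
If $b$ satisfies \eqref{e:b}, then $\phi$ is not virtually foliated.
\end{proposition}
\begin{proof}
Suppose that $\F$ exists on a cover $M'$ of degree $d$. The set of tilted
corners is invariant under $\pi_1(M')$, and we count it modulo this group. Each
link gives $d$ disjoint pairs of partners, so by lemma \ref{l:pair} the count is
at least $d$ times the number of links. Each pattern has $d$ lifts, so by lemma
\ref{l:cycle} the count is at most $d$ times the total capacity. This
contradicts lemma \ref{l:network}(b).
\end{proof}

\begin{remark}
The sheets, and the flow lines used to compare them, avoid the singular orbits,
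and lemma \ref{l:sides}(b) was applied only to regular orbits. So the proof is
unchanged if the singular orbits in $M'$ are dynamically blown up in the sense
of Mosher \cite{Mo}. No finite cover has even an \emph{almost} transverse
foliation.
\end{remark}

\section{Perfect fits}\label{s:fits}

The space $\mathcal O$ of flow lines in $\Mt$ is a plane with two transverse
singular foliations \cite{FM}. A \df{perfect fit} is a proper embedding into
$\mathcal O$ of a closed square with one vertex removed, which takes horizontal
and vertical segments into unstable and stable leaves and has no singular point
in its interior. Surgery on regular orbits often creates perfect fits, in a way
that depends on the signs of the surgeries and of the rectangles between the
orbits; compare \cite{BI}. We have to check that ours does not.

\begin{proposition}\label{p:fits}
For all sufficiently large $b$, the flow $\phi$ has no perfect fits.
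\end{proposition}
\begin{proof}
Call a point of $\mathcal O$ \df{marked} if it is a lift of a core coming from
$P$. The lifts of the cores from $\Sigma$ are singular points. The marked and
singular points form a closed discrete set, and no two of them lie on a common
leaf.

The complement of the lifted cores in $\mathcal O$ is covered by the universal
cover of $X\setminus(P\cup\Sigma)$. Hence an open foliated rectangle in
$\mathcal O$ with no marked or singular points develops onto the interior of an
empty rectangle of $X$, well defined up to powers of $F$. Its sides have finite
length by proposition \ref{p:realize}(iv). The blow-up of the closed rectangle
is a compact disk in $Y$ and lifts to $\widetilde Y$, so the original rectangle
has compact closure in $\mathcal O$.

Suppose there is a perfect fit $R$. If its interior had only finitely many
marked points, we could shrink $R$ toward the missing vertex until it had none,
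and then $R$ would be compact. So there is a sequence of marked points
$v_1,v_2,\dots$ in the interior that converges to the missing vertex. We may
take it to be strictly monotone in both coordinates.

\smallskip
\emph{Suppose the sequence has positive slope.}
By inserting finitely many marked points between successive terms, we may assume
that $v_i$ and $v_{i+1}$ span an empty rectangle. By proposition
\ref{p:realize}(ii) it comes from an edge of a polygon $g_i$. The rectangles on
the two sides of $v_i$ occupy opposite quadrants, so $g_{i-1}$ and $g_i$ are
joined by the link of $v_i$. In particular they lie in consecutive layers.

If $g_i$ is in a higher layer than $g_{i-1}$, then the corner of $g_i$ at $v_i$
is linked downward. By lemma \ref{l:network}(a) its corner at $v_{i+1}$ is linked
upward, so $g_{i+1}$ is higher still. Thus the sequence of layers can descend
for a while, but once it rises it rises forever. This is impossible, since there
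are only finitely many layers.

\smallskip
\emph{Suppose the sequence has negative slope.}
Take a compact rectangle in the interior of $R$ that has $v_1$, $v_2$ and $v_3$
in its interior. The leaves through $v=v_2$ cut it into four pieces. Number them
counterclockwise, starting with a positive quadrant. The \df{size} $\sigma_j$ of
the $j$th piece is the product of the flat lengths of its two sides at $v$,
measured in one flat chart for that quadrant. It does not depend on the chart.

There is a constant $K$, independent of $b$, with two properties. First, a piece
of size less than $1/K$ has no marked point in its interior, because a power of
$F$ carries it into a small neighborhood of a point of $P$. Second, a piece of
size greater than $K$ has a singular point in its interior. To see this, take
the rectangle of proposition \ref{p:realize}(iii) in the same quadrant. If the
size of the piece exceeds $\Lambda$ times the area of that rectangle, then some
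image of the rectangle under a power of $F$ has both sides shorter than those of
the piece. Its far vertex lifts to a singular point inside the piece. Hence
\[
\sigma_1,\sigma_3\le K,\qquad \sigma_2,\sigma_4\ge 1/K .
\]

Now continue one flat chart counterclockwise around $v$. Let the four sides at
$v$ have lengths $x_1,y_1,x_2,y_2$ in turn. The loop $\mu$ closes up in $\Mt$, so
when we return to the first side its length is $\Lambda^{-2b}x_1$. Therefore
\[
\frac{\sigma_1\sigma_3}{\sigma_2\sigma_4}
=\frac{(x_1y_1)(x_2y_2)}{(y_1x_2)(y_2\Lambda^{-2b}x_1)}=\Lambda^{2b}.
\]
This is impossible once $\Lambda^{2b}>K^4$.
\end{proof}

We can now put the pieces together.

\begin{theorem}\label{t:main}
Let $f$ be an orientation-preserving pseudo-Anosov homeomorphism of a closed
oriented surface, having a singularity with an odd number of prongs. Then Dehn
surgery along closed orbits, in a finite cover of the suspension of $f$, yields
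a pseudo-Anosov flow $\phi$ on a closed hyperbolic three-manifold $M$ such that
\begin{enumerate}
\item[a.] $\phi$ has no perfect fits, and
\item[b.] no finite cover of $M$ has a foliation transverse to the lift of
$\phi$.
\end{enumerate}
\end{theorem}
\begin{proof}
The interior of $Y$ is the mapping torus of a pseudo-Anosov map of a punctured
surface, so it is hyperbolic \cite{Th2}. By the hyperbolic Dehn surgery theorem
\cite{Th3}, a filling is hyperbolic provided we avoid finitely many slopes on
each boundary torus. Choose the slopes at $\Sigma$ accordingly, take $b$ large,
and apply propositions \ref{p:obstruction} and \ref{p:fits}.
\end{proof}

Such maps $f$ exist, for instance in genus two with four three-pronged
singularities \cite{MS}. By proposition \ref{p:even}, a counterexample must have
an odd-pronged orbit. Both conclusions of the theorem pass to finite covers, so
by \cite{Ag} there are also examples in which $M$ fibers over the circle.

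Theorem \ref{t:stallings} requires a quasimorphism that is a rotation number.
This requirement cannot be met by deforming the quasimorphism and passing to a
cover:

\begin{corollary}
There is a closed hyperbolic three-manifold $M$, and a connected component $Q$
of the space of uniform quasimorphisms on $\pi_1(M)$, such that no element of
$Q$ restricts on a subgroup of finite index to a multiple of a rotation number,
even up to bounded error.
\end{corollary}
\begin{proof}
Take $M$ and $\phi$ from theorem \ref{t:main}. The quasimorphisms adapted to
$\phi$ form a component $Q$ \cite{CL2}. A rotation number as in the statement
would be adapted to the lift of $\phi$ to a finite cover. By proposition
\ref{p:adapted} the lifted flow would regulate a slithering, whose leaves would
form a transverse foliation.
\end{proof}

\section{Questions}

Our obstruction says nothing about flows all of whose singular orbits have an
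even number of prongs. These are virtually foliated, but the foliation of
proposition \ref{p:even} need not be uniform. If such a flow has no perfect
fits, does it regulate a slithering in some finite cover?

Odd prongs do not by themselves prevent a transverse foliation, as suspensions
show. Proposition \ref{p:obstruction} comes from one finite system of linear
inequalities on the frequencies of tilted corners. Is every failure to be
virtually foliated detected by counting in this way?

Finally, theorem \ref{t:stallings} is proved only for hyperbolic manifolds, and
it passes through the construction of a flow. Stallings' theorem holds for all
closed irreducible three-manifolds. Is there a direct topological proof that
gives the same generality for slitherings?

\end{document}
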